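# Crystalline Order and the Low-Energy Spectrum of the Quantum Dimer Model from Exact Energy Inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the square-lattice quantum dimer model spontaneously breaks translation symmetry for every $V\le 0$, including the purely kinetic point $V=0$. The resulting crystal has the symmetry of the columnar, plaquette or mixed phase. For $V\le-5/3$ we exclude the plaquette phase and bound the columnar order parameter from below. The explicit condition in the previous proof of order required $V<-10^{43}$. For arbitrary $V$ we show that if the gap in the $B_2(\pi,\pi)$ irrep closes more slowly than $L^{-2}$, the four levels of the columnar multiplet become degenerate faster than $L^{-2}$. Our unconditional proof of order does not reach $0<V\le0.6$, where the evidence for columnar order remains numerical.

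---

Broken symmetries of quantum lattice models are usually inferred from finite systems. For the square-lattice quantum dimer model, Sharma, Manna, Rao and Sreejith [1] computed the lowest energy in each irreducible representation (irrep) of the space group with neural networks. Gap scaling at sizes $L\le32$ suggested a fourfold degenerate columnar ground state for $V\le0.4$. A later fixed-node Monte Carlo study [2] extended this evidence to $V=0.5$, with similar signatures at $V=0.6$. Both conclusions rest on an extrapolation in $L$.

Reflection positivity and infrared bounds [3–5] give statements that hold at all sizes. We apply them here to the height field of the dimers, with two modifications. First, we treat the attractive interaction as a Gaussian stiffness on each of four height sublattices. Second, since this stiffness vanishes at $V=0$, we derive a substitute from the plaquette flips alone. The resulting inequality has exponent $3/2$ in place of $2$, which is still enough to make the height field flat.

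## I. Quantum Dimer Model (QDM)

The basis states $\sigma$ are the fully packed dimer coverings of an $L\times L$ torus, with $L\ge8$ even. Let $\nu_p=1$ if the plaquette $p$ carries two parallel dimers, and $\nu_p=0$ otherwise. The operator $F_p$ rotates such a pair, $\sigma\mapsto\sigma^p$, and annihilates all other states. The Hamiltonian [6] is

$$H=-\sum_pF_p+V\sum_p\nu_p. \tag{1}$$

Effective field theory predicts a crystal for $V<1$ [7], although a gapless state without long-range order has also been proposed at $V=0$ [8]. Numerical studies disagree on the type of crystal. They report plaquette order above $V\approx-0.2$ [9] or $V\approx0.6$ [10], mixed order over wide ranges [11,12], or columnar order for all $V<1$ [13,14].

To our knowledge, order has been proved only in the nearly classical regime. Giuliani and Lieb [15] showed that the attractive model is reflection positive and obtained long-range order from a Peierls argument. At zero temperature their sufficient condition is $\sum_{n\ge2}n^2a^n<3/7$, with $a=18\,[32/(|V|-16)]^{1/24}$. This unoptimized condition requires $|V|>10^{43}$.

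Our primary result, Theorem 1, establishes crystalline order on the whole half-line $V\le0$. Theorem 2 rules out plaquette order for $V\le-5/3$. Theorem 3 holds for every $V$ and identifies what the gaps studied in Refs. [1,2] imply.

## II. Heights and energy inequalities

### A. Heights and order parameters

We use the standard height representation [16,17]. Let $n_b$ be the occupation of the bond $b$, and call the site $(x,y)$ even if $x+y$ is even. The height $h_p$ changes by $\frac14-n_b$ when we cross $b$ with its even end on our left. The total changes around the two cycles of the torus are the winding numbers, which $H$ conserves.

In the zero-winding sector $h$ is single valued. We label a plaquette by its lower left corner, and fix $h$ up to a global integer by $h_{(0,0)}\in-\frac38+\mathbb Z$. The plaquettes with coordinate parities (even, even), (odd, even), (odd, odd) and (even, odd) form sublattices $\alpha=0,1,2,3$, on which

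$$h_p\in\tfrac{2\alpha-3}{8}+\mathbb Z. \tag{2}$$

A flip at $p$ changes $h_p$ by $\pm1$ and leaves the other heights fixed.

This sector is connected by flips. A plaquette of maximal height can always be flipped downward, and doing so does not lower $\min h$ as long as $\max h-\min h\ge1$. Repeating this step leads to $\max h-\min h=\frac34$, which is a perfect columnar state. Flipping the highest sublattice then cycles through the four columnar states. By the Perron–Frobenius theorem the sector has a unique lowest state $\psi$, which is positive and p4m invariant. We denote its energy by $E_0$ and its expectation values by $\langle\cdot\rangle$, and set $\hat H=H-E_0$.

Let $\phi_r$ be $2\pi$ times the mean height of the four plaquettes around the site $r$. These heights are $\phi_r/2\pi\pm\frac18$ and $\phi_r/2\pi\pm\frac38$, and the dimer at $r$ separates the highest from the lowest. Checking the four cases against Eq. (2) gives

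$$e^{i\phi_r}=(-1)^x\,[n_{x}(r)-n_{-x}(r)]+i(-1)^y\,[n_{y}(r)-n_{-y}(r)],$$

where $n_{\pm\mu}(r)$ is the occupation of the bond leaving $r$ in the direction $\pm\mu$. The spatial average of $e^{i\phi_r}$ is $2(C_x+iC_y)$, where $\vec C$ is the columnar order parameter of Ref. [1]. The same four cases show that the mean heights $m_\alpha$ of the sublattices obey

$$C_x-C_y=m_2-m_0,\qquad C_x+C_y=m_3-m_1. \tag{3}$$

For odd $\ell<L$, let $\phi_r^\ell$ be the average of $\phi$ over the $\ell\times\ell$ box centered at $r$. Let $\bar\phi$ be its average over the torus. The coarse-grained order parameter is

$$Z_\ell=L^{-2}\sum_re^{i\phi_r^\ell},\qquad Z_1=2(C_x+iC_y).$$

Each term equals $e^{i\phi_r}e^{i(\phi_r^\ell-\phi_r)}$, so it is a local function of the dimers.

Lattice symmetries act by $\phi\mapsto\pm\phi+\text{const}$. Hence $Z_\ell$ and $e^{i\bar\phi}$ transform like $Z_1$. Unit translations along $x$ and $y$ send $Z$ to $-Z^*$ and $Z^*$, and a $\pi/2$ rotation about the origin sends $Z$ to $iZ$.

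For a function $f$ of the configuration, write $\delta_pf=f(\sigma^p)-f(\sigma)$. The eigenvalue equation for $\psi$ gives

$$\langle f\psi|\hat H|f\psi\rangle=\frac12\sum_{p,\sigma}\nu_p\,\psi(\sigma)\psi(\sigma^p)\,|\delta_pf|^2\le\frac12\sum_p\langle\nu_p|\delta_pf|^2\rangle. \tag{4}$$

Each dimer borders two plaquettes, so $\sum_p\nu_p\le L^2/2$ and $\langle\nu_p\rangle\le\frac12$.

### B. Response to a tilt field

Let $J_{p,x}$ be the occupation of the right side of $p$ minus that of its left side. Define $J_{p,y}$ in the same way from the top and bottom sides. Then

$$h_{p+\hat\mu}-h_{p-\hat\mu}=\pm J_{p,\mu},\qquad \sum_p\nu_p=\frac{L^2}{2}-\frac12\sum_{p,\mu}J_{p,\mu}^2, \tag{5}$$

with a sign that depends only on $p$ and $\mu$. A negative $V$ thus acts as a Gaussian stiffness within each sublattice.

For real fields $g_{p,\mu}$, let $E(g)$ be the lowest eigenvalue of $H-\sum g_{p,\mu}J_{p,\mu}$ over all winding sectors.

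**Proposition.** *For all $g$,*

$$E(g)\ge E(0)-\frac1{2|V|}\sum_{p,\mu}g_{p,\mu}^2\qquad(V<0), \tag{6}$$

$$E(g)\ge E(0)-40\sum_{p,\mu}|g_{p,\mu}|^{3/2}\qquad(V\le0). \tag{7}$$

The proof is in Appendices A and B. Inequality (7) is the main new tool.

By Eq. (5), each winding number is a linear combination of the $J_{p,\mu}$. A ground state with nonzero winding would therefore gain energy linearly in a suitable small $g$, contradicting Eq. (7). Hence $\psi$ is the unique global ground state for $V\le0$, and $E(0)=E_0$.

### C. From energies to fluctuations

Let $D=\sum g_{p,\mu}J_{p,\mu}$ and $s>0$. Let $\beta$ be the term subtracted in Eq. (6) or (7) for the field $sg$. The Proposition states that $\pm sD\le\hat H+\beta$, so $(\hat H+\beta)^{-1/2}sD(\hat H+\beta)^{-1/2}$ has norm at most one. Taking the matrix element of $sD$ between a normalized state $\Phi$ and $D\Phi$ gives

$$s^2S^2\le(e+\beta)(Q+\beta S), \tag{8}$$

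where $S=\langle\Phi|D^2|\Phi\rangle$, $e=\langle\Phi|\hat H|\Phi\rangle$ and $Q=\langle D\Phi|\hat H|D\Phi\rangle$.

## III. Order in the ground state

### A. Crystalline order for $V\le0$

We write $\|X\|=\langle X^2\rangle^{1/2}$ for a real diagonal observable $X$.

**Theorem 1.** *Let $V\le0$ and let $\ell<L$ be odd. For every site $r$,*

$$\|\phi_r^\ell-\bar\phi\|\le140\,\ell^{-1/5},\qquad \langle|Z_\ell|^2\rangle\ge1-2\times10^4\,\ell^{-2/5}. \tag{9}$$

The constants are crude, and the second bound is positive only for $\ell\gtrsim6\times10^{10}$. This block size does not depend on $L$ or $V$, so the theorem gives long-range order of a fixed local observable.

*Proof.* We apply Eq. (8) with $\Phi=\psi$ to $D=\phi^\ell_{r+n\hat\mu}-\phi_r^\ell$, where $1\le n\le\ell$.

By Eq. (5), $\phi_{r+\hat\mu}-\phi_r=\frac\pi2(\pm J_{p,\mu}\pm J_{p',\mu})$, where $p$ and $p'$ border the bond $(r,r+\hat\mu)$. A unit shift of the box thus corresponds to the sum of two fields, each with $\ell^2$ entries of modulus $\pi/2\ell^2$. The $3/2$-norm of this sum is at most $\pi\ell^{-2/3}$. For $n$ unit shifts the triangle inequality gives $(\sum|g|^{3/2})^{2/3}\le\pi\ell^{1/3}$. We may therefore take

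$$\beta=Bs^{3/2},\qquad B^2=1600\,\pi^3\ell.$$

Next write $D=\sum_{r'}c_{r'}\phi_{r'}$, where $\sum c_{r'}^2\le2\ell^{-2}$. A flip changes $\phi$ by $\pm\pi/2$ at the four corners of the plaquette. Equation (4) and the Cauchy–Schwarz inequality give

$$Q\le\pi^2\sum_{r'}c_{r'}^2\le Q_0,\qquad Q_0=2\pi^2\ell^{-2}.$$

If $S>0$, choose $s$ so that $\beta S=Q_0$. Since $e=0$, Eq. (8) gives $(Q_0/BS)^{4/3}S^2\le2Q_0^2/S$. This rearranges to

$$S^{5/2}\le2^{3/2}Q_0B^2=6400\sqrt2\,\pi^5/\ell<20^5/\ell.$$

We conclude that

$$\|\phi^\ell_{r\pm n\hat\mu}-\phi_r^\ell\|\le20\,\ell^{-1/5}\qquad(0\le n\le\ell). \tag{10}$$

We now sum over scales. The variable $\phi_r^{3\ell}$ is the mean of nine translates of $\phi_r^\ell$. On average these are reached by $4/3$ shifts of length $\ell$, so $\|\phi_r^{3\ell}-\phi_r^\ell\|\le\frac43\cdot20\,\ell^{-1/5}$.

Let $\ell_*$ be the largest number of the form $3^k\ell$ below $L$. Every translate of a box of side $\ell_*$ is reached by at most four of the shifts in Eq. (10), and $\bar\phi$ is the mean over all translates. Hence $\|\bar\phi-\phi_r^{\ell_*}\|\le4\cdot20\,\ell_*^{-1/5}$.

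Since $4<\frac43(1-3^{-1/5})^{-1}<7$, this last step is smaller than the tail of the geometric series, and the total is at most $7\cdot20\,\ell^{-1/5}$. This is the first bound. The second follows from

$$|Z_\ell|^2=L^{-4}\sum_{r,r'}\cos(\phi_r^\ell-\phi_{r'}^\ell)\ge1-L^{-2}\sum_r(\phi_r^\ell-\bar\phi)^2.\qquad\blacksquare$$

### B. Absence of plaquette order for $V\le-5/3$

A plaquette phase has $|C_x|=|C_y|$. The next result keeps the distribution of $\vec C$ away from both diagonals, without any coarse-graining.

**Theorem 2.** *Let $V\le-5/3$ and $c(V)=\frac12-0.645/\sqrt{|V|}$, which is positive. As $L\to\infty$, the probability under $|\psi|^2$ that*

$$\big|\,|C_x|-|C_y|\,\big|\ge c(V)$$

*tends to one. In particular, $\liminf_{L\to\infty}\langle|\vec C|^2\rangle\ge c(V)^2$.*

*Proof.* Let $\tau_\alpha\in[0,\frac12]$ be the distance from $m_\alpha$ to the set in Eq. (2). The allowed heights on a sublattice have unit spacing, so every configuration satisfies

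$$\frac4{L^2}\sum_{p\in\alpha}(h_p-m_\alpha)^2\ge\tau_\alpha(1-\tau_\alpha). \tag{11}$$

We bound the left side from above within a single phase.

*Selecting a phase:* Pass to a subsequence along which the law of $(\tau_0,\tau_2)$ converges, and let $(\tau_0^*,\tau_2^*)$ lie in the support of the limit. Choose a Lipschitz function $u(\tau_0,\tau_2)\in[0,1]$ that equals one near this point and vanishes beyond a distance $\epsilon$ from it.

Then $\langle u^2\rangle$ stays bounded away from zero, and we set $\Phi=u\psi/\langle u^2\rangle^{1/2}$. Since $\delta_pu=O(L^{-2})$, Eq. (4) gives $e=O(L^{-2})$.

The state $\Phi$ is invariant under translations in $(2\mathbb Z)^2$, so $\langle\Phi|\nu_p|\Phi\rangle$ takes a single value $\bar\nu_\alpha$ on each sublattice. Two plaquettes that share only a corner cannot both be flippable. Hence $\bar\nu_0+\bar\nu_2\le1$.

*Bounding each mode:* The sublattice $\alpha$ is itself a square torus. Let $d$ be a real normalized eigenvector of its graph Laplacian, with eigenvalue $\omega^2=4-2\cos k_x-2\cos k_y>0$. Summation by parts gives

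$$D=\sum_{p\in\alpha}d_ph_p=\omega^{-2}\sum\nabla d\cdot\nabla h.$$

By Eq. (5), this $D$ has $\sum g^2=\omega^{-2}$. Thus $\beta=bs^2$ with $b=1/(2|V|\omega^2)$.

In the state $\psi$, Eq. (8) with $s\to0$ gives $\langle D^2\rangle\le(8|V|)^{-1/2}/\omega$. It follows that $S=O(1/\omega)$ in the state $\Phi$, uniformly in $L$.

For $\omega$ above a fixed $\omega_0>0$ we can do better. Insert $\delta_p(uD)=u\,\delta_pD+D(\sigma^p)\,\delta_pu$ into Eq. (4) to get $Q\le\bar\nu_\alpha/2+O(1/L)$. With $s^2=1/L$, Eq. (8) becomes

$$S^2\le(Le+b)(Q+bS/L)\le\frac{\bar\nu_\alpha}{4|V|\omega^2}+O(1/L).$$

*Summing the modes:* The left side of Eq. (11) is $4L^{-2}$ times the sum of $D^2$ over all nonzero modes. Those with $\omega<\omega_0$ contribute $O(\omega_0)$ to its expectation in $\Phi$. As $\omega_0$ is arbitrary,

$$\tau_\alpha^*(1-\tau_\alpha^*)-\epsilon\le\frac I2\sqrt{\frac{\bar\nu_\alpha}{|V|}}+o(1),\qquad I=\int\frac{d^2k}{(2\pi)^2}\frac1\omega,$$

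for $\alpha=0,2$. Appendix C shows that $I<0.645$. Using $\bar\nu_0+\bar\nu_2\le1$ and letting $\epsilon\to0$, we find

$$\Lambda:=[\tau_0^*(1-\tau_0^*)]^2+[\tau_2^*(1-\tau_2^*)]^2\le\frac{I^2}{4|V|}<\frac1{16}.$$

Put $T=\tau_0^*+\tau_2^*$. On the line $T=\frac12$ one has $\Lambda=\frac1{16}+2(\tau_0^*\tau_2^*)^2$, and $\Lambda$ increases in each variable. Therefore $T<\frac12$. Rescaling the point onto that line, and using the concavity of $\tau(1-\tau)$, gives $\Lambda\ge(2T)^2/16$. Hence $T\le I/\sqrt{|V|}$.

This holds at every point in the support of every limiting law, and likewise for the sublattices $1$ and $3$. By Eqs. (2) and (3),

$$|C_x-C_y|\ge\tfrac12-\tau_0-\tau_2,\qquad|C_x+C_y|\ge\tfrac12-\tau_1-\tau_3.$$

The smaller of the two left sides is $\big|\,|C_x|-|C_y|\,\big|$. $\blacksquare$

## IV. Broken symmetries and space group resolved gaps

### A. Possible symmetries of the crystal

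Let $G_0$ be the group generated by the horizontal and vertical mirrors through plaquette centers. It contains $(2\mathbb Z)^2$, has index eight in p4m, and is the kernel of the action on $Z_\ell$. The mixed phase has symmetry $G_0$. The columnar phase has in addition one unit translation, and the plaquette phase has in addition a diagonal mirror.

**Corollary.** *Let $V\le0$. Take any infinite-volume limit of $|\psi|^2$ and decompose it into components ergodic under $(2\mathbb Z)^2$. Almost every component has exactly the symmetry of the columnar, plaquette or mixed phase. It therefore has four or eight distinct images under p4m.*

*Proof.* Let $\theta$ be one of the mirrors generating $G_0$. For a real local function $O$, put $X=O-O\circ\theta$, and let $X_j$ be its translate by $2j$ perpendicular to the mirror. A parallel mirror maps $X_j$ to $-X_{j'}$. Reflection positivity, Eq. (A7), then gives $\langle X_jX_{j'}\rangle\le0$ once the two supports are separated.

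It follows that the mean square of $n^{-1}\sum_{j=1}^nX_j$ is $O(1/n)$ in the limiting measure. So $X$ has zero expectation in almost every component. Taking a countable spanning set of functions $O$, we see that almost every component is $G_0$ invariant.

By Eq. (9), $\langle\cos(\phi_r^\ell-\phi_{r'}^\ell)\rangle\ge1-O(\ell^{-2/5})$ uniformly in $r$, $r'$ and $L$. The spatial average $\zeta_\ell$ of $e^{i\phi_r^\ell}$ in the limiting measure thus has mean square modulus tending to one. Since $|\zeta_\ell|\le1$, almost every component has $\zeta_\ell\ne0$ for some $\ell$.

Any symmetry of the component fixes this $\zeta_\ell$. The group $\mathrm{p4m}/G_0\cong D_4$ acts on the complex plane as the symmetries of a square. The stabilizer of a nonzero point is trivial, or is generated by reflection in an axis (columnar) or in a diagonal (plaquette). $\blacksquare$

The first half of this argument is a selection rule of the kind derived for the $J_1$–$J_2$ model by Zhang and Paul [18]. The existence of order comes from Theorem 1.

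### B. Gaps for arbitrary $V$

In the notation of Ref. [1], the functions $e^{i\bar\phi}$, $\cos2\bar\phi$ and $\sin2\bar\phi$ belong to the irreps $p_{\rm long}$, $B_1(0,0)$ and $B_2(\pi,\pi)$. Let $\Delta_p$, $\Delta_{B_1}$ and $\Delta_{B_2}$ be the lowest eigenvalues of $\hat H$ in these irreps, within the zero-winding sector.

We use $e^{i\bar\phi}$ as a Lieb–Schultz–Mattis twist [19]. A constraint of this type for dimer models was obtained in Ref. [20], and the associated rotor spectrum appears in the effective theory of Ref. [13].

**Theorem 3.** *For every real $V$,*

$$\Delta_p\le\pi^2/L^2,\qquad\min(\Delta_{B_1},\Delta_{B_2})\le4\pi^2/L^2. \tag{12}$$

*Suppose in addition that $L^2\Delta_{B_2}\to\infty$, and put $\Delta=\min(\Delta_{B_2},1)$. Then $\bar\phi$ concentrates on the columnar angles $\frac\pi2\mathbb Z$, and*

$$\Delta_p,\ \Delta_{B_1}=O\big(L^{-2}e^{-L\sqrt\Delta/8}\big). \tag{13}$$

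*If also $V\le0$, the order in Theorem 1 is columnar, in the sense that $Z_\ell$ concentrates on the coordinate axes.*

*Proof.* A flip changes $\bar\phi$ by $\pm2\pi/L^2$. Equation (4) with $f=e^{i\bar\phi}$ gives the bound on $\Delta_p$. With $f=e^{2i\bar\phi}$ it gives

$$\Delta_{B_1}\langle\cos^22\bar\phi\rangle+\Delta_{B_2}\langle\sin^22\bar\phi\rangle\le4\pi^2/L^2,$$

which completes Eq. (12).

Now put $y=\sin2\bar\phi$ and $\kappa=L\sqrt\Delta/4\pi$. The function $\sinh\kappa y$ belongs to $B_2$, and $\kappa|\delta_py|\le\sqrt\Delta/L\le\frac14$. Equation (4) gives

$$\Delta\,\langle\sinh^2\kappa y\rangle\le\tfrac14e^{1/2}\Delta\,\langle\cosh^2\kappa y\rangle.$$

Hence $\langle\sinh^2\kappa y\rangle\le1$. As $\kappa\to\infty$, this shows that $y\to0$ in probability. It also shows that $|y|\ge0.8$ has probability $O(e^{-1.6\kappa})=O(e^{-L\sqrt\Delta/8})$.

For $m=1,2$, let $f_m(\bar\phi)$ equal $e^{im\phi_c}$ within a distance $\pi/6$ of each columnar angle $\phi_c$, and interpolate linearly in between. Then $f_1$ belongs to $p_{\rm long}$ and $f_2$ belongs to $B_1$. Both satisfy $\langle|f_m|^2\rangle\to1$ and $\delta_pf_m=O(L^{-2})$. For large $L$, $\delta_pf_m$ vanishes unless $|y|\ge0.8$. Equation (4) now gives Eq. (13).

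Finally, $\operatorname{Im}Z_\ell^2$ belongs to $B_2$ and changes by at most $4\pi/L^2$ in a flip. Thus $\langle(\operatorname{Im}Z_\ell^2)^2\rangle\le4\pi^2/(L^2\Delta_{B_2})\to0$. $\blacksquare$

*Comparison with numerical gaps:* The irrep $p_{\rm long}$ is two-dimensional, so Eq. (12) places four levels within $4\pi^2/L^2$ at every $V$. Their collapse does not by itself signal order. The $L^{-2}$ scaling of the $B_1$ and $B_2$ gaps reported for $V>0.6$ [2] is the slowest decay that the smaller of the two can have.

The quantity that selects the columnar multiplet is $L^2\Delta_{B_2}$. Its divergence is a weaker requirement than the saturation of $\Delta_{B_2}$ suggested in Refs. [1,2]. Those data support this hypothesis but do not prove it.

## V. Conclusions

We have proved that the square-lattice QDM is a crystal for all $V\le0$, with at least four symmetry-related phases, and that it has no plaquette order for $V\le-5/3$. These statements involve no extrapolation in system size. At $V=0$ the Hamiltonian has no potential energy, so the order there is produced by the flips alone.

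Two parts of the numerical picture remain unproved. For $V>0$ our reflection argument does not apply, and only Theorem 3 is available. In addition, we select columnar order over mixed order, and over plaquette order when $-5/3<V\le0$, only under the hypothesis $L^2\Delta_{B_2}\to\infty$. A proof of this one gap estimate would establish columnar order for all $V\le0$.

## Appendix A: Proof of the Proposition

We follow the ground-state reflection method of Kennedy, Lieb and Shastry [5] and the minimization argument of Ref. [4]. The mixing step below is what allows us to reach $V=0$. Throughout, $V\le0$.

*Cutting the torus:* Cut along two vertical lines through plaquette centers, a distance $L/2$ apart, and identify the halves by reflection. Horizontal cuts are treated in the same way.

Let $\mathcal H$ be the real space spanned by those dimer patterns on the bonds touching one half that cover each of its sites once. Physical states are the vectors in $\mathcal H\otimes\mathcal H$ whose two patterns agree on the cut bonds. As matrices they are block diagonal, with one block for each pattern on the cut bonds.

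For a cut plaquette $p$, let $A_p$ remove the dimer from its vertical side and occupy its two cut bonds. It gives zero if that dimer is absent. The projectors $n_p=A_p^TA_p$ and $P_p=A_pA_p^T$ satisfy $n_pP_p=0$. On physical states, $H-\sum gJ$ equals

$$K_1\otimes1+1\otimes K_2-\sum_{p\ \rm cut}\Big[A_p\otimes A_p+A_p^T\otimes A_p^T+|V|\,n_p\otimes n_p+\gamma_p\,(n_p\otimes1-1\otimes n_p)\Big], \tag{A1}$$

where $\gamma_p=\pm g_{p,x}$. The operator $K_i$ contains the terms of all plaquettes inside half $i$, together with $\frac12(VP_p-g_{p,y}J_{p,y})$ for each cut plaquette.

Using $K_i$ on both sides and setting $\gamma=0$ gives the Hamiltonian for a field $g^{(i)}$. This field copies $g$ from half $i$ to its mirror image, reversing the $x$ components. On the cut plaquettes it keeps $g_{p,y}$ and sets $g_{p,x}=0$.

For positive semidefinite matrices, define

$$f_p(\rho',\rho)=\operatorname{Tr}\big(\sqrt{\rho'}A_p\sqrt\rho\,A_p^T\big),\qquad M_p(\rho)=\operatorname{Tr}\big(\sqrt\rho\,n_p\sqrt\rho\,n_p\big).$$

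These functions are nonnegative, homogeneous of degree one, and increasing in each argument. They are jointly concave by Lieb's theorem [21]. We claim that every density matrix $\rho$ on $\mathcal H$ satisfies

$$\mathcal E_i(\rho):=\operatorname{Tr}\rho K_i-\sum_p\Big[f_p(\rho,\rho)+\tfrac{|V|}2M_p(\rho)\Big]\ge\tfrac12E(g^{(i)}). \tag{A2}$$

If $\rho$ is block diagonal, then $\sqrt\rho$ is a normalized physical state of energy $2\mathcal E_i(\rho)$, and the claim is the variational principle. A general $\rho$ becomes block diagonal after averaging over conjugation by the signs $(-1)^{n_b}$ of the cut bonds. These conjugations preserve $\mathcal E_i$, so by convexity the averaging does not raise it.

Let $w(x)$ stand for either $x^2/2|V|$ or $40|x|^{3/2}$. In the second case assume $|g_{p,\mu}|\le1$. We now show that

$$E(g)\ge\tfrac12\big[E(g^{(1)})+E(g^{(2)})\big]-\sum_{p\ \rm cut}w(\gamma_p). \tag{A3}$$

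*Schmidt decomposition:* Write a real ground state of (A1) as $\Psi=\sum_j\lambda_j\,u_j\otimes v_j$, with complete orthonormal bases and $\lambda_j\ge0$. Let $\rho_1$ and $\rho_2$ be its reduced density matrices. Drop the index $p$, and put $a_{jk}=\langle u_j|A|u_k\rangle$ and $b_{jk}=\langle v_j|A|v_k\rangle$.

For a density matrix with eigenvalues $r_j$, define in its eigenbasis

$$\Gamma_\gamma(\rho)=\sum_{jk}A_{jk}^2\sqrt{r_k\,(r_j+\gamma^2r_k)},\qquad\text{so that }\Gamma_0(\rho)=f(\rho,\rho).$$

The identity $(2ab)^2+(a^2-b^2)^2=(a^2+b^2)^2$ and the Cauchy–Schwarz inequality give

$$\begin{aligned}&\big\langle A\otimes A+A^T\otimes A^T+\gamma(n\otimes1-1\otimes n)\big\rangle_\Psi\\&\qquad=\sum_{jk}\lambda_k\big[2\lambda_ja_{jk}b_{jk}+\gamma\lambda_k(a_{jk}^2-b_{jk}^2)\big]\le\Gamma_\gamma(\rho_1)+\Gamma_\gamma(\rho_2).\end{aligned}\tag{A4}$$

With $\xi_{jk}=\langle u_j|n|u_k\rangle-\langle v_j|n|v_k\rangle$ we also have

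$$M(\rho_1)+M(\rho_2)-2\langle n\otimes n\rangle_\Psi=\sum_{jk}\lambda_j\lambda_k\xi_{jk}^2\ge\sum_j\lambda_j^2\xi_{jj}^2\ge\langle n\otimes1-1\otimes n\rangle_\Psi^2. \tag{A5}$$

*The quadratic case:* Use Eq. (A4) at $\gamma=0$, Eq. (A5), and the bound $\gamma x-|V|x^2/2\le\gamma^2/2|V|$. The result is

$$E(g)\ge\mathcal E_1(\rho_1)+\mathcal E_2(\rho_2)-\sum_p\gamma_p^2/2|V|.$$

With Eq. (A2) this proves Eq. (A3) for the quadratic $w$. It also covers the other $w$ when $V\le-1$, because $|\gamma_p|\le1$.

*Mixing, for $-1\le V\le0$:* Equations (A4) and (A5) give $E(g)\ge\tilde{\mathcal E}_1(\rho_1)+\tilde{\mathcal E}_2(\rho_2)$. Here $\tilde{\mathcal E}_i$ is $\mathcal E_i$ with each $f_p(\rho,\rho)$ replaced by $\Gamma_{\gamma_p}(\rho)$. Put $\eta_p=|\gamma_p|^{3/2}\le1$. By Eq. (A2), it suffices to construct, for each $\rho$, a density matrix $\rho'$ with

$$\mathcal E_i(\rho')\le\tilde{\mathcal E}_i(\rho)+20\sum_p\eta_p. \tag{A6}$$

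The matrices $U_p^\pm=\pm A_p+A_p^T+1-n_p-P_p$ are orthogonal and act only on the bonds of $p$. Independently for each cut plaquette, let $W_p=1$ with probability $1-\eta_p$, and $W_p=U_p^\pm$ with probability $\eta_p/2$ each. Let $W$ be the product of the $W_p$ in a fixed order, and set $\rho'=\mathbb E[W\rho W^T]$.

Averaging over the sign removes the cross terms, so

$$\mathbb E[W_p\rho W_p^T]\ge(1-\eta_p)\rho+\eta_pA_p\rho A_p^T.$$

The factors $W_q$ with $q\notin\{p,p\pm\hat y\}$ commute with $A_p$, $A_p^T$ and $W_p$, and conjugation by them preserves $f_p$ and $M_p$. Keep only the event $W_{p+\hat y}=W_{p-\hat y}=1$, and use monotonicity and concavity. With $\bar\eta_p=\eta_{p-\hat y}+\eta_p+\eta_{p+\hat y}$, this gives

$$f_p(\rho',\rho')\ge\pi_p\,f_p(\rho+\eta_pA_p\rho A_p^T,\rho),\qquad M_p(\rho')\ge\pi_pM_p(\rho),$$

where $\pi_p=(1-\eta_{p-\hat y})(1-\eta_p)(1-\eta_{p+\hat y})\ge1-\bar\eta_p$.

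We have $M_p(\rho)\le1$, and $\Gamma_\gamma(\rho)\le\operatorname{Tr}\rho(n+P)\le1$ for $|\gamma|\le1$. The Lemma of Appendix B therefore yields

$$f_p(\rho',\rho')\ge\Gamma_{\gamma_p}(\rho)-\bar\eta_p-\eta_p/3,\qquad M_p(\rho')\ge M_p(\rho)-\bar\eta_p.$$

It remains to bound the change in $\operatorname{Tr}\rho K_i$. A term of $K_i$ commutes with $W$ unless it shares a bond with some $p$ that has $W_p\ne1$. Each $p$ shares bonds with one interior term, of norm at most $4$, and with three cut terms, of norm at most $1$. Hence $\operatorname{Tr}(\rho'-\rho)K_i\le2(4+3)\sum_p\eta_p$.

The three errors add up to at most $(14+\frac{10}3+\frac32)\sum_p\eta_p$. This proves Eq. (A6), and with it Eq. (A3).

*Removing the field:* The function $\mathcal F(g)=E(g)+\sum w(g_{p,\mu})$ is continuous and tends to infinity with $g$. Choose a minimizer with the fewest nonzero components. For $w=40|x|^{3/2}$ it satisfies $|g_{p,\mu}|\le1$, because deleting a component changes $E$ by at most $|g_{p,\mu}|$.

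Suppose some $g_{p,\mu}\ne0$, and cut through $p$ perpendicular to $\mu$. Equation (A3) reads $\mathcal F(g)\ge\frac12[\mathcal F(g^{(1)})+\mathcal F(g^{(2)})]$, so both reflected fields are minimizers. At least one of them has fewer nonzero components than $g$, a contradiction. The minimum is therefore attained at $g=0$, which proves Eqs. (6) and (7). $\blacksquare$

*Reflection positivity of $\psi$:* At $g=0$, Eqs. (A2), (A4) and (A5) show that $\sqrt{\rho_1}$ is a ground state. By uniqueness, the matrix $\psi$ equals $\sqrt{\rho_1}$. For a real function $O$ of one half and the corresponding mirror $\theta$, we recover the positivity found in Ref. [15]:

$$\langle O\,(O\circ\theta)\rangle=\operatorname{Tr}(\psi O\psi O)\ge0. \tag{A7}$$

## Appendix B: A trace inequality

**Lemma.** *Let $\rho$ be a real density matrix and $A$ a real matrix. For $\eta>0$ put $\rho_\eta=\rho+\eta A\rho A^T$. Then*

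$$\Gamma_\gamma(\rho)\le f(\rho_\eta,\rho)+\frac{|\gamma|^3}{3\eta}.$$

*Proof.* We use the variational representation of the geometric mean [22]. For $t>0$ define

$$\begin{aligned}R_t&=\min_Y\operatorname{Tr}\big[Y^T\rho_\eta Y+t(A-Y)\rho(A-Y)^T\big],\\ \tilde R_t&=\min_Y\operatorname{Tr}\big[Y^T\rho Y+\gamma^2Y\rho Y^T+t(A-Y)\rho(A-Y)^T\big].\end{aligned}$$

In the first problem, label rows by the eigenvectors of $\rho_\eta$, with eigenvalues $s_j$. Label columns by those of $\rho$, with eigenvalues $r_k$. The entries then decouple, and a minimizer is

$$Y_{jk}=y_{jk}A_{jk},\qquad y_{jk}=\frac{tr_k}{s_j+tr_k}\in[0,1],$$

with $y_{jk}=0$ if $r_k=0$. The minimum is $R_t=\sum A_{jk}^2\,tr_k(1-y_{jk})$. The second problem decouples in the eigenbasis of $\rho$, with $r_j+\gamma^2r_k$ in place of $s_j$.

Since $\int_0^\infty t^{-1/2}\,sr\,(s+tr)^{-1}dt=\pi\sqrt{sr}$, we obtain

$$\Gamma_\gamma(\rho)-f(\rho_\eta,\rho)=\frac1\pi\int_0^\infty(\tilde R_t-R_t)\,t^{-3/2}\,dt.$$

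For the minimizer $Y$ above, put $z=\operatorname{Tr}(\rho A^TY)=\sum r_kA_{jk}^2y_{jk}\ge0$. We have three bounds:

$$\operatorname{Tr}(Y\rho Y^T)\le z,\qquad z^2\le\operatorname{Tr}(Y^TA\rho A^TY),\qquad\operatorname{Tr}(Y^T\rho_\eta Y)\le tz.$$

The first uses $y_{jk}^2\le y_{jk}$. The second is the Cauchy–Schwarz inequality with $\operatorname{Tr}\rho=1$. The third uses $s_jy_{jk}=tr_k(1-y_{jk})$. The last two imply $\eta z^2\le tz$, so $z\le t/\eta$.

Using this $Y$ as a trial matrix in $\tilde R_t$ gives $\tilde R_t-R_t\le\gamma^2z-\eta z^2\le\gamma^4/4\eta$. Using the zero matrix gives $\tilde R_t-R_t\le tz\le t^2/\eta$. Therefore

$$\Gamma_\gamma(\rho)-f(\rho_\eta,\rho)\le\frac1{\pi\eta}\int_0^\infty\min\big(t^2,\gamma^4/4\big)\,t^{-3/2}\,dt=\frac{2\sqrt2}{3\pi}\frac{|\gamma|^3}{\eta}\le\frac{|\gamma|^3}{3\eta}.\qquad\blacksquare$$

## Appendix C: The lattice integral

Let $c_n=4^{-n}\binom{2n}{n}$. Expand $1/\omega$ in powers of $(\cos k_x+\cos k_y)/2$. The odd moments of this quantity vanish, and its moment of order $2m$ is $c_m^2$. Hence

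$$2I=\sum_{m\ge0}c_{2m}c_m^2=1+\frac3{32}+\sum_{m\ge2}c_{2m}c_m^2.$$

We use the Wallis inequality $c_n\le[\pi(n+\frac14)]^{-1/2}$ [23], together with $(m+\frac18)(m+\frac14)^2\ge(m+\frac15)^3$ for $m\ge1$. These bound the $m$th term by $(2\pi^3)^{-1/2}(m+\frac15)^{-3/2}$.

This function is convex, so its sum over $m\ge2$ is at most its integral from $3/2$ to infinity. That integral equals $2(3.4\,\pi^3)^{-1/2}<0.195$. Thus $2I<1.289$, and $I<0.645$.
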